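# Free Burnside groups of even exponent: from 8000 to 3648

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free Burnside group B(m,n) is infinite for m ≥ 2 and every n ≥ 3648 divisible by 16. In particular, B(2,4096) is infinite. The previous bound, due to Lysenok, was 8000.

## 1. Introduction

Let B(m,n) be the free group of rank m ≥ 2 modulo all n-th powers.

For odd n, Novikov and Adian [17] proved that B(m,n) is infinite when n ≥ 4381. The bound was lowered to 665 by Adian [1] and to 557 by Atkarskaya, Rips and Tent [3]. Recent preprints give 491 [10], 449 [15] and 413 [14].

These results say nothing about exponents with small odd part. Ivanov [8, 9] proved that B(m,n) is infinite for all n ≥ 2⁴⁸. Lysenok [12] proved it for multiples of 16 with n ≥ 8000, and hence for all n ≥ 8000. Coulon [5] gave a geometric proof without an explicit bound. To my knowledge, 8000 is still the best proved bound, and 2¹³ is the least power of two for which the problem has been settled negatively. (Adian [2] outlined the bound 101 for odd n. McCammond [16] announced a bound for all n, which I recall as 1260. I know of no complete published proof of either.)

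**Theorem.** *Let m ≥ 2, and let n ≥ 3648 be divisible by 16. Then B(m,n) is infinite. Moreover, every finite 2-subgroup of B(m,n) embeds in a direct power of the dihedral group of order 2n.*

So parts (a) and (c) of Theorem A of [8] hold for n = 2¹². We do not address its parts (b) and (d).

If 16 does not divide n, then n has an odd divisor k ≥ n/8, and B(m,n) maps onto B(2,k). This gives:

**Corollary.** *If B(2,k) is infinite for all odd k ≥ k₀, then B(m,n) is infinite for every n ≥ max(3648, 8k₀).*

Thus B(m,n) is infinite for every n ≥ 5320 using [1], for every n ≥ 4456 using [3], and for every n ≥ 3648 using [15] or [14].

**Sources of ideas.** The scheme of coning off, passing to a quotient and rescaling is due to Delzant and Gromov [7], and in the even case to Coulon [5]. Bending paths at cone points comes from the theory of rotating families [6]. Inequality (P3) below is a Behrstock inequality [4]. Lemma 5.1 is a Greendlinger lemma, proved by Lyndon's curvature count.

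The algebra in Section 2 follows ideas of Ivanov, Lysenok and Coulon. Lemma 2.1 corresponds to [8, Theorem C(e)]. Proposition 2.4 is a version of Lysenok's theorem [13], which we prove in the form we need.

The new part is the quantitative geometry of Sections 4–8. It uses injective hulls and a cone-off whose hyperbolicity constant is only seven times the original one. No local-to-global theorem is needed.

**Conventions.** Throughout, 16 divides n and n ≥ 3648. Put (x|y)_m = (d(m,x)+d(m,y)−d(x,y))/2. A metric space is called *hyperbolic* if

d(x,y)+d(z,t) ≤ max{d(x,z)+d(y,t), d(x,t)+d(y,z)} + 2

for all points. Equivalently, (x|z)_m ≥ min{(x|y)_m, (y|z)_m} − 1.

Our only external tools are the following facts from Lang [11, Propositions 1.2, 1.3, 3.1 and Sections 2–3].

- Injective metric spaces are geodesic. In such a space, closed balls B(x_i,r_i) with r_i ≥ 0 and r_i+r_j ≥ d(x_i,x_j) have a common point, and every finite group of isometries fixes a point. Complete real trees are injective.
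- For a metric space Y, let Δ(Y) be the set of functions f with f(x)+f(y) ≥ d(x,y). The injective hull H(Y) ⊂ Δ(Y), with the supremum metric, is injective and contains Y isometrically, with d(f,y) = f(y). It is hyperbolic if Y is.
- There is a 1-Lipschitz map P: Δ(Y) → H(Y) with P(f) ≤ f. It is canonical, so it commutes with the isometries of Y.

## 2. Finite subgroups

Let 𝔻 be the dihedral group of order 2n, and C its cyclic subgroup of order n. Write K² for the subgroup generated by the squares of K. It contains all commutators. If T is a subgroup of a direct power of 𝔻, then T has exponent dividing n, T² is abelian, and all elements x^{n/2} and [x^{n/4},y] are central of order at most 2.

A *block system* in a group G is a conjugation-invariant family of finite subgroups, called *blocks*, with the following data and axioms.

Each block T has an integer *level* t(T) ≥ 0. The levels are bounded, and the trivial group is the only block of level 0. Every other block comes with a homomorphism χ: T → 𝔻 whose image contains C. Its kernel is F_T. An element x ∈ T is a *rotation* if χ(x) ∈ C∖{1}, and a *reflection* if χ(x) ∉ C.

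A subgroup or element is *small* if it lies in a block. Its level t(·) is the least level of such a block. Blocks T, T′ of positive level must satisfy:

- **(B1)** T embeds in a direct power of 𝔻.
- **(B2)** A subgroup of T has level t(T) if and only if it contains a rotation.
- **(B3)** Suppose K ≤ T, gKg⁻¹ ≤ T′, and t(K) = t(T) = t(T′). Then some g′ conjugates T onto T′ and acts on K by conjugation as g does. If T = T′, one can take g′ ∈ T.
- **(B4)** Some homomorphism from T to a block of lower level is the identity on F_T.

By (B2), an element of T² of level less than t(T) lies in F_T. A subgroup without rotations has χ-image of order at most 2. In a given block, A denotes an element mapping to a generator of C, and z = A^{n/2}.

**Lemma 2.1.** *Let F be small and normal in E ≤ G. Suppose that E/F is infinite cyclic, or that it is infinite dihedral and the preimages of its subgroups of order 2 are small. Then some homomorphism from E to a block is the identity on F.*

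*Proof.* Fix a block T₀ ≥ F of level t(F). In the cyclic case, send a lift of the generator to the element of T₀ supplied by (B3).

In the dihedral case, E is an amalgam over F of two small groups containing F with index 2. It suffices to map each such group F₁ to T₀, fixing F.

Suppose t(F₁) > t(F), and work in a block of level t(F₁) containing F₁. Then F₁ contains a rotation and F does not. So F₁ ≤ R×⟨z⟩, where R = χ⁻¹χ(F) has no rotations. Projection to R fixes F and lowers the level of F₁. Repeating this, we reach t(F₁) = t(F). Now apply (B3) with K = F and g = 1. ∎

Call a small element w *deep* if, for every block T of level t(w) containing w, it is the square of an element of T².

**Lemma 2.2.** *Let K be small.*

(a) *For each s ≥ 0, some homomorphism φ from K to a block of level at most s fixes every element of K² of level at most s.*

(b) *If v ∈ K² and x ∈ K, then v² is deep and t([v,x]) ≤ t(v²).*

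*Proof.* (a) If t(K) > s, apply (B4) in a block of level t(K). The elements in question are fixed, and they lie in the square subgroup of the image of K. Induct on t(K).

(b) Part (a) with s = t(v²) gives v² = φ(v)² in one block. By (B3), the same holds in all the relevant blocks, so v² is deep.

Suppose s = t([v,x]) > t(v²), and take φ for this s. It fixes v² and [v,x], so its target has level s. The element χφ(v) ∈ C has trivial square, so it is central in 𝔻. Hence χ([v,x]) = 1, contrary to (B2). ∎

Let U be small of level s > 0, and place it in a block of level s. Let sgn_U: U → ℤ/2 take the value 1 exactly on reflections. Its kernel is generated by the elements of U of level s. So sgn_U is independent of the block and is compatible with conjugation in G.

**Lemma 2.3.** *Let K be small and s > 0, with t(K²) ≤ s. Then some homomorphism σ: K → ℤ/2 restricts to sgn_U on every subgroup U ≤ K of level s.*

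*Proof.* We prove more. Let K and a set W lie in a small group H. Assume that for all v, v′ ∈ W and x ∈ K:

(∗) v² is a deep element of K, t([v,x]) ≤ t(v²), and t([v,v′]) ≤ max{t(v²), t(v′²)}.

We show by induction on t(H) that σ can also be chosen to kill v² for every v ∈ W. If t(H) < s, take σ = 0. If t(H) = s, restrict sgn_H.

Otherwise let T ≥ H be a block of level t(H), put F = F_T, and let W₀ = {v ∈ W : t(v²) < t(T)}. By (∗), the χ-image of ⟨K,W₀⟩ is elementary abelian. So ⟨K,W₀⟩ ≤ R×⟨z⟩, where R is F or ⟨F,J⟩ for a reflection J. Accordingly let R′ be F or ⟨F,Jz⟩. Let π be the projection to R. It does not change squares or commutators.

Put a = A^{n/8} and b = a². Since 16 divides n, we have a ∈ T². Note that z = a⁴ and bR′b⁻¹ = R. For x ∈ R′, put ε(x) = π(x)⁻¹bxb⁻¹. This element is central of order at most 2. As T² is abelian,

ε(x) = (x⁻¹ax·a⁻¹)² if x ∈ F, and ε(x) = (x⁻¹ax·a)² otherwise.

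In both cases ε(x) is the square of an element of F∩T². Set

K′ = ⟨π(K), ε(R′)⟩, W′ = π(W₀) ∪ {u ∈ F∩T² : u² ∈ K′}.

Then K′² = K². Lemma 2.2(b), applied in T, shows that (K′,W′) satisfies (∗). Both lie in R, which has lower level. Induction gives σ′ on K′. Put σ = σ′π.

Clearly σ kills v² for v ∈ W₀. Let v ∈ W∖W₀. Then v² is a rotation lying in K, so v² ∈ Fz. Since v² is deep, v² = u² with u ∈ T². One of the elements u′ = ub^{±1} lies in F∩T², and u′² = v²z = π(v²). So u′ ∈ W′ and σ(v²) = 0.

Finally, a subgroup U ≤ K of level s has no rotations of T, so it lies in R or in R′. If U ≤ R, then σ|U = σ′|U = sgn_U. If U ≤ R′, then bUb⁻¹ ≤ K′, and σ′ kills ε(U). Hence σ(x) = σ′(bxb⁻¹) = sgn_U(x) for x ∈ U. ∎

**Proposition 2.4.** *Let g, y ∈ G and y_i = gⁱyg⁻ⁱ. If ⟨y₀,…,y₅⟩ is small, then it is normalized by g.*

*Proof.* It suffices to prove

y₃y₂⁻¹ = y₁y₀⁻¹,

since the conjugates of this identity by powers of g put every y_i in ⟨y₀,y₁,y₂⟩.

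Put K_j = ⟨y₀,…,y_j⟩ and s = t(K₃). We may assume s > 0. Let T ≥ K₃ be a block of level s. If t(K₂) = s, then (B3) gives x ∈ T with xy_ix⁻¹ = y_{i+1} for i = 0,1,2. The commutator y₁y₀⁻¹ commutes with x², which is the required identity.

Suppose t(K₂) < s. Then K₂ and gK₂g⁻¹ contain no rotations, but together they generate a group that does. So their χ-images are distinct reflection subgroups. Hence y₁, y₂ ∈ F_T, and y₀ is a reflection. The sign of y₁ is therefore 0 in K₃ and 1 in gK₃g⁻¹. This contradicts Lemma 2.3 once we show t(K₄²) ≤ s.

The group K₄² is generated by conjugates of the elements y_i² and [y_i,y_j] with 0 ≤ i,j ≤ 4. All have level at most s, except possibly [y₀,y₄]^{±1}. By Lemma 2.2(a), it is enough to exclude s′ = t([y₀,y₄]) > s.

Apply Lemma 2.2(a) to K₅ and s′, and put Y_i = χφ(y_i) ∈ 𝔻. By (B2), [Y₀,Y₄] and [Y₁,Y₅] are nontrivial, while Y₁ commutes with Y₀ and Y₄. An element of 𝔻 commuting with two noncommuting elements is central. This contradicts [Y₁,Y₅] ≠ 1. ∎

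## 3. The induction

A *stage* consists of a group G with a block system, an isometric action of G on a space X, and a G-invariant set 𝓛 of bi-infinite geodesics, called *lines*. It must satisfy the following conditions, where "translates" means "translates nontrivially".

- **(S1)** X is injective and hyperbolic.
- **(S2)** The stabilizer E_L of a line L acts on L as a discrete infinite cyclic or infinite dihedral group, with small kernel F_L. The least translation length ℓ_L is at least 2/21. An element that translates L stabilizes no other line.
- **(S3)** Every element of G is small or translates a line.
- **(S4)** If u ∉ E_L, x,y ∈ L and x′,y′ ∈ uL, then d(x,y)+d(x′,y′)−d(x,x′)−d(y,y′) ≤ 2(7ℓ_L+4).
- **(S5)** A subgroup of G with a small subgroup of index 2 is small.

**Proposition 3.1.** *Given a stage (G,X), there are a normal subgroup N generated by n-th powers, a stage (G/N, X̄), and an equivariant (1/7)-Lipschitz map X → X̄.*

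*Proof of the Theorem.* The free group G₀, acting on its Cayley tree, is a stage. The lines are the axes, and the only block is trivial. Condition (S4) holds because distinct translates of an axis L overlap in length less than 2ℓ_L.

Iterate Proposition 3.1 to get G₀ → G₁ → ⋯. At each step the stable translation length of an element is divided by at least 7. By (S2) and (S3), every element eventually becomes small, and then its n-th power is trivial. So the direct limit is B(m,n).

A finite 2-subgroup of B(m,n) lifts isomorphically to some G_k. The lift is small by repeated use of (S5), so it embeds in a power of 𝔻. In particular, its squares commute.

If B(m,n) were finite, a Sylow 2-subgroup would map onto the wreath product (ℤ/4) ≀ (ℤ/4), which is 2-generated of exponent 16. But the squares of the two standard generators of this group do not commute. ∎

The rest of the paper proves Proposition 3.1. Fix a stage.

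## 4. Coordinates along lines

Parametrize each line L, and adjoin two formal ends L^± by setting

d(x,L^±) = lim_{t→∞} (d(x,L(±t)) − t).

Define the *height* and *coordinate*

h_L(x) = (d(x,L⁻)+d(x,L⁺))/2, c_L(x) = (d(x,L⁻)−d(x,L⁺))/2.

Put ∠_L(x,y) = |c_L(x)−c_L(y)|. On X we have h_L ≥ 0, and h_L vanishes on L. Hyperbolicity for x, y, L⁻, L⁺ gives

d(x,y) ≤ h_L(x)+h_L(y)+∠_L(x,y)+2, (1)

d(x,y) ≥ h_L(x)+h_L(y)+∠_L(x,y)−2 if ∠_L(x,y) > 1. (2)

Let M ≠ L be a line, and let u translate M by ℓ_M. By (1), d(x,ux) ≤ 2h_M(x)+ℓ_M+2. So (S4) gives, for x,y ∈ L,

d(x,y) ≤ h_M(x)+h_M(y)+ℓ_M+7ℓ_L+6. (3)

Define the distance between ends of distinct lines by the corresponding double limit. It is finite by (3), though possibly negative. Put d(L⁻,L⁺) = 0. Hyperbolicity, (1) and (2) extend to distinct ends by taking limits.

An *object* is a point or a line. Both ends a^± of a point a are a itself. For distinct objects put

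D(a,b) = ½ max{d(a⁺,b⁺)+d(a⁻,b⁻), d(a⁺,b⁻)+d(a⁻,b⁺)}.

Thus D = d on X, and D(x,L) = h_L(x). For every point x we have D(a,b) ≤ D(a,x)+D(x,b).

For a ≠ L, let I_L(a) be the interval with endpoints c_L(a^±), and let I_L(a)⁺ be its closed 2-neighbourhood. Let ∠_L(a,b) be the distance between the intervals I_L(a) and I_L(b). For distinct objects, with L and M lines:

- **(P1)** D(a,b) ≤ D(a,L)+D(L,b)+∠_L(a,b)+2.
- **(P2)** If ∠_L(a,b) > 1, then D(a,b) ≥ D(a,L)+D(L,b)+∠_L(a,b)−2.
- **(P3)** If ∠_L(a,M) > 1, then I_M(a) ⊂ I_M(L)⁺.

To see this, note that 2D(a,L) = h_L(a⁺)+h_L(a⁻)+|I_L(a)|. For either pairing of the ends of a and b, the two angles sum to at most |I_L(a)|+|I_L(b)|+2∠_L(a,b), with equality if the intervals are disjoint. So (1) and (2) give (P1) and (P2).

The interval I_M(L) has the same length as I_L(M), and its midpoint is (h_L(M⁻)−h_L(M⁺))/2. Estimating d(a^±,M⁻) and d(a^±,M⁺) by (1) and (2) now gives (P3).

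**Lemma 4.1.** *Let L ≠ M be lines, and let Q be either ℓ_M+7ℓ_L+6 or ℓ_L+7ℓ_M+6. Then*

D(L,M) ≥ −1 and |I_L(M)| ≤ Q + 2 min{D(L,M), 1}.

*The set c_L(M) lies within distance 3 of I_L(M) and has diameter at most Q+4.*

*Proof.* Let S ≥ S′ be the two sums defining D = D(L,M). Then D = S/2 and |I_L(M)| = (S−S′)/2. Hyperbolicity for the four ends gives D ≥ −1, and also D ≤ 1 whenever |I_L(M)| > 1. Taking limits in (3) gives (S+S′)/2 ≥ −Q. This proves the displayed bounds.

If x ∈ M and ∠_L(x,M) > 1, then (P2) and D(x,M) = 0 give ∠_L(x,M) ≤ 2−D. The remaining assertions follow. ∎

**Lemma 4.2.** *Let [x,y] be a geodesic segment. Then c_L([x,y]) lies within distance 3 of the interval between c_L(x) and c_L(y). If ∠_L(x,y) > α+2 with α > 0, then [x,y] has a subsegment [a,b] with ∠_L(a,b) = α on which h_L ≤ 3.*

*Proof.* Let p ∈ [x,y] have coordinate more than 1 away from both c_L(x) and c_L(y). Apply (2) to d(x,p) and d(p,y), and (1) to their sum. This gives

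2h_L(p)+∠_L(x,p)+∠_L(p,y)−∠_L(x,y) ≤ 6.

Both claims follow, the second by continuity of c_L. ∎

## 5. The new relations

Let V = {v ∈ 𝓛 : ℓ_v ≤ 6}. For v ∈ V put

q = 7ℓ_v+12, Λ = nℓ_v, Θ = 3q+25.

These constants always refer to the line at which an angle is measured. Since (n−112)ℓ_v ≥ 3536·2/21 > 336, we have

**Λ > 16q + 144.** (4)

This is the only use of the size of n. By Lemma 4.1, distinct v,w ∈ V satisfy |I_v(w)| ≤ q+2 and diam c_v(w) ≤ q+4.

By (S5) and Lemma 2.1, E_v embeds in (E_v/F_v)×T for some block T. Let A translate v by ℓ_v, and put ρ_v = Aⁿ. The second coordinate of ρ_v is trivial. So ⟨ρ_v⟩ is independent of A and normal in E_v. Also A^{n/2} centralizes F_v, and A^{n/2}JA^{−n/2} = ρ_vJ for every J ∈ E_v reversing v.

Let N be the normal subgroup generated by all ρ_v, and let Ḡ = G/N. Bars denote images modulo N. From now on, "object" means an element of X ⊔ V. For a point a, put ρ_a = 1. Since ρ_v translates v by Λ, (P1) and (P2) give:

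If ∠_v(a,b) > Λ/2+3, then D(a,ρ_v^{±1}b) < D(a,b)−2 for one choice of sign. (5)

We use (5) only when a,b are points or lie in different N-orbits.

**Lemma 5.1.**

(a) *Let 1 ≠ g ∈ N and x ∈ X. Either some v ∈ V has ∠_v(x,gx) ≥ Λ−q−6, or two distinct v ∈ V have ∠_v(x,gx) ≥ Λ−3q−32. In particular, N acts freely on X.*

(b) *N∩E_v = ⟨ρ_v⟩ for v ∈ V.*

*Proof.* Let |g| be the least number of factors from the groups ⟨ρ_v⟩ needed to write g. We induct on k = |g|. We add to (a) the claim that each line found is *removable*, meaning |rg| < |g| for some r ∈ ⟨ρ_v⟩.

Part (a) up to k implies (b) for elements with |g| ≤ k. Indeed, take g ∈ N∩E_v with |g| minimal in its coset ⟨ρ_v⟩g. If g ≠ 1, apply (a) with x ∈ v. The line found must be v, since all other angles are at most q+4. Removability then contradicts minimality.

So we prove (a) for k, assuming (b) below k.

*Step 1: diagrams.* Write g = r₁⋯r_k with 1 ≠ r_i ∈ ⟨ρ_{v_i}⟩. Take a disc with a boundary point o and k punctures. Map its fundamental group to G, sending the standard generators to the r_i and the boundary to g. Label the lifts of o and of the punctures in the universal cover equivariantly by translates of x and of the v_i.

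A *map* is a connected graph embedded in the disc, whose vertices are o and the punctures, which has the boundary circle as an edge, and whose faces have at least three sides. Lifting a face labels its corners by objects, up to a common translation. The *outer face* is the face along the boundary. We normalize it so that its boundary side has labels x and gx.

Every line labelling a corner of the outer face is removable. Indeed, an arc from the corner x to that corner defines a loop which can be taken as the first of a system of standard generators.

No line v labels two corners of one face. To see this, join two such corners by a diagonal. If they lie at distinct punctures, the two corresponding factors can be merged, contradicting minimality of k. If they lie at one puncture, the diagonal is a loop enclosing j other punctures. Here 1 ≤ j < k, since no face is a monogon. The product of the j corresponding factors stabilizes v, so it lies in ⟨ρ_v⟩ by induction. Then j+1 factors can be merged, again a contradiction.

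*Step 2: a good map.* Call a pair a,b of labels of a face *direct* if

D(a,b) ≤ D(a,u)+D(u,b)+5

for every other line u labelling that face.

Choose an embedded spanning tree whose total D-length is within 1 of the infimum. Together with the boundary it forms a map with one face. Suppose a tree side (a,b) fails to be direct because of u. Then D(a,u) and D(u,b) are both less than D(a,b)−4. Replacing that edge by the appropriate one of these two diagonals gives a spanning tree shorter by more than 4, which is impossible.

So there are maps in which every side other than the boundary side is direct. Choose one with the largest number of edges. This number is bounded by Euler's formula.

*Step 3: wide corners.* Call a corner labelled by a line v *wide* if its neighbouring labels a,b satisfy ∠_v(a,b) > 11. We claim that a wide corner belongs to the outer face, and that

∠_v(x,gx) ≥ ∠_v(a,b) − 4. (6)

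Let e ≠ v be a label of the face. Among sequences of its labels v = u₀, u₁, …, u_j = e whose intermediate terms are lines, minimize Σ(D(u_i,u_{i+1})+5), and then minimize j. The terms are distinct, and (v,u₁) is direct. So u₁ ∈ {a,b}, since otherwise we could add a diagonal.

Minimality and (P1) give ∠_{u_i}(u_{i−1},u_{i+1}) > 3 for 0 < i < j. Downward induction using (P3) gives I_{u_i}(e) ⊂ I_{u_i}(u_{i+1})⁺ for i < j. Thus I_v(e) lies in I_v(a)⁺ or in I_v(b)⁺.

Going around the face from a to b while avoiding v, we meet a side with one label of each type. Its angle at v exceeds 7, so by (P2) it is not direct. It is therefore the boundary side, and (6) follows.

*Step 4: counting.* Going once around a puncture shifts coordinates by a nonzero multiple of Λ. So at a puncture of degree j, the angles of the j corners sum to at least Λ−j(q+2). By (4), a puncture without wide corners has degree at least 6.

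Give weight 1 to wide corners, weight 1/3 to the other corners at punctures, and weight 0 to corners at o. A face with f sides has weight at most f−2, because the outer face has two corners at o. Euler's formula gives Σ(f−2) = 2k−1. Therefore

Σ_{punctures} (2 − total weight at the puncture) ≥ 1.

A positive term comes from a puncture with exactly one wide corner and degree j ≤ 3, and equals (4−j)/3. So there is such a puncture of degree 1, or there are two such punctures. In the second case the two lines are distinct, by Step 1. By (6), each has

∠_v(x,gx) ≥ Λ − j(q+2) − 11(j−1) − 4.

This proves (a). ∎

## 6. The blocks of Ḡ

Say that v ∈ V *separates* objects a,b if ∠_v(a,b) ≥ q+9. It separates them *strongly* if ∠_v(a,b) ≥ 2q+15. By (P2), a separating line satisfies D(a,v), D(v,b) ≤ D(a,b)−2.

**Lemma 6.1.** *Suppose distinct lines v,w separate a,b. After possibly exchanging v and w,*

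I_v(b) ⊂ I_v(w)⁺, I_w(a) ⊂ I_w(v)⁺, and D(a,v), D(v,w) ≤ D(a,w)−2.

*Proof.* One of ∠_v(w,a), ∠_v(w,b) exceeds 1. In the first case, (P3) gives I_w(a) ⊂ I_w(v)⁺, so ∠_w(v,b) ≥ 5. Then (P3) gives I_v(b) ⊂ I_v(w)⁺, so ∠_v(a,w) ≥ 5. Now apply (P2).

In the second case, (P3) gives ∠_w(v,a) ≥ 5. This is the first case with v and w exchanged. ∎

For distinct N-orbits ā, b̄ of objects, let D̄(ā,b̄) ≥ −1 be the infimum of D over their lifts.

**Lemma 6.2.** *Let K ≤ Ḡ preserve {ā,b̄}, where ā ≠ b̄. Let K₀ be the subgroup of K fixing ā. One of the following holds.*

(i) *K is the isomorphic image of a subgroup of G preserving a pair of lifts {a,b}.*

(ii) *K₀ fixes some v̄ ∉ {ā,b̄}, with v ∈ V, such that D̄(ā,v̄) and D̄(v̄,b̄) are at most D̄(ā,b̄)−1. The same bound holds for D̄(v̄,κv̄) whenever κ ∈ K moves v̄.*

*Proof.* Choose lifts with D(a,b) < D̄(ā,b̄)+1. Let 𝒫 be the set of b′ ∈ Nb such that some lift of an element of K maps {a,b} to {a,b′}. For b′ ∈ 𝒫 we have D(a,b′) = D(a,b). So by (5), all angles between a and b′ are at most Λ/2+3.

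If 𝒫 = ⟨ρ_a⟩b, every element of K has a lift preserving {a,b}. No nontrivial element of N preserves this pair, by Lemma 5.1 and (S2). So (i) holds. Assume from now on that 𝒫 is larger.

*Claim 1. If b₁,b₂ ∈ 𝒫 lie in different ⟨ρ_a⟩-orbits, then for some r ∈ ⟨ρ_a⟩ one line strongly separates a from both b₁ and rb₂.*

Write b₂ = gb₁ with g ∈ N. Let x₀ be a point of b₁, or b₁ itself if it is a point. Choose r ∈ ⟨ρ_a⟩, x ∈ ⟨ρ_{b₁}⟩x₀ and x′ ∈ rg⟨ρ_{b₁}⟩x₀ with d(x,x′) within 1 of the infimum. Since rb₂ ≠ b₁, we have x′ ∈ Nx∖{x}.

Lemma 5.1 gives w with ∠_w(x,x′) ≥ Λ−3q−32. By (5), w is none of a, b₁, rb₂. Lemma 4.1 gives

∠_w(x,x′) ≤ ∠_w(b₁,a) + ∠_w(a,rb₂) + 3(q+2) + 6.

Each of the two angles on the right is therefore at least Λ/2−6q−47, which exceeds 2q+15. This proves Claim 1.

Among the lines strongly separating a from some b₁ ∈ 𝒫, choose v with D(a,v) within 1 of the infimum.

*Claim 2. For every b₂ ∈ 𝒫 there is r ∈ ⟨ρ_a⟩ such that v separates a and rb₂.*

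We may assume b₂ ∉ ⟨ρ_a⟩b₁. Take w and r from Claim 1. We may also assume w ≠ v. By the choice of v, Lemma 6.1 applies to a,b₁ without exchanging v and w. Thus I_v(b₁) ⊂ I_v(w)⁺ and I_w(a) ⊂ I_w(v)⁺.

The second inclusion gives ∠_w(v,rb₂) > 1, so I_v(rb₂) ⊂ I_v(w)⁺ by (P3). Hence ∠_v(a,rb₂) ≥ (2q+15)−(q+6) = q+9. This proves Claim 2.

After translating v by an element of ⟨ρ_a⟩, we may assume that it separates a,b. By Claim 2, each element of K has a lift g such that a ∈ {ga,gb} and v separates ga,gb. So both v and g⁻¹v separate a,b.

If ga = a, then D(a,g⁻¹v) = D(a,v), and Lemma 6.1 forces g⁻¹v = v. In general, either g⁻¹v = v or D(v,g⁻¹v) ≤ D(a,b)−2. Finally, D(a,v) and D(v,b) are at most D(a,b)−2, which also shows that v̄ ≠ ā, b̄. So (ii) holds. ∎

Define the blocks of Ḡ as follows.

- The *old blocks* are the images of the blocks of G, with the same levels. Finite subgroups of G embed in Ḡ, since they fix points and N acts freely.
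- The *new blocks* are the stabilizers Ē_v = E_v/⟨ρ_v⟩ of the orbits v̄, for v ∈ V. They have one common level, higher than all old levels. The map χ is the quotient by F_v.

**Proposition 6.3.** *This is a block system, and Ḡ satisfies (S5).*

*Proof.* We first prove two facts.

*(α) A rotation of Ē_v fixes no orbit of objects other than v̄.* Suppose it fixes another. Apply Lemma 6.2 to the cyclic group it generates, keeping v̄ as one member of the pair. Each use of (ii) lowers D̄ by at least 1, so eventually (i) holds. Then an element translating a line also fixes a point or another line. This is impossible.

*(β) Any two homomorphic sections K → G of a finite subgroup K ≤ Ḡ are conjugate in G.* Each section fixes a point of X. Repeated use of Lemma 6.2 joins the images of these two points by a finite sequence of K-fixed orbits, such that each consecutive pair has lifts fixed by a common section. So, after conjugating by an element of N, it suffices to compare two sections fixing the same object.

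If the object is a point, the sections are equal. If it is a line v, then K has no rotations. The sections agree on K∩F_v, and on a reflection they differ by some ρ_v^j. They are therefore conjugate by A^{jn/2}.

By (β), the image of a small subgroup of G has the same level as that subgroup. Axioms (B1), (B2) and (B4) for old blocks follow. For (B3), lift K into T and ḡKḡ⁻¹ into T′. By (β), the induced isomorphism between these lifts is a conjugation in G. So (B3) in G applies.

For new blocks, (B1) and (B4) follow from the embedding of E_v in Section 5. A subgroup without rotations is the image of a small subgroup of E_v, so it has lower level. Old blocks fix points of X/N, so by (α) they contain no rotation of a new block. This gives (B2). In (B3), fact (α) shows that the conjugating element maps the orbit v̄ of T to that of T′, so it serves as g′ itself.

For (S5), let K have a small subgroup K₀ of index 2. Then K₀ fixes some ā. Apply Lemma 6.2 repeatedly, starting from the K-orbit of ā. Eventually K lifts or fixes an orbit of objects. If it fixes some v̄, it is small. If it fixes a point of X/N, it lifts, because N acts freely.

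So suppose K lifts. Then it fixes a point of X/N. By (α), K₀ is the image of a small subgroup of G. By (β), its lift inside the lift of K is small. Now (S5) in G shows that K is small. ∎

## 7. The cone-off

For distinct objects a,b define the weight

w(a,b) = max{D(a,b), 7j/2},

where j ∈ {0,1,2} is the number of lines among a,b. A *chain* is a finite sequence of objects. Its weight is the sum of the weights of its links. Let d′ be the infimum of the weights of chains. Let d̄ be the induced metric on N-orbits, obtained by taking the infimum over lifts. We have d′ ≤ d on X, and distinct orbits of lines are at d̄-distance at least 7.

Deleting interior points and loops from a chain does not increase its weight. So in estimates we may assume that chains are *reduced*: their terms are distinct and their interior terms are lines.

*Positions* on a chain a₀,…,a_k are numbers s_i with s_{i+1}−s_i = w(a_i,a_{i+1}). Let the chain have weight S, let e be an object, and put

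μ = (d′(e,a₀)+d′(e,a_k)−S)/2.

With the normalization s₀ = μ−d′(e,a₀), the triangle inequality gives s₀ ≤ 0 ≤ s_k and

d′(e,a_i) ≥ μ+|s_i|. (7)

**Lemma 7.1.** *Suppose a reduced chain, a choice of positions and a point m satisfy D(m,a_i) ≥ μ+|s_i| for all i, for some real μ. Then (ξ|η)_m ≥ μ−3 for all ends ξ of a₀ and η of a_k.*

*Proof.* All products are based at m. We interpret (ξ|ξ)_m as +∞ for an end of a line. Any two ends of a_i have product at least μ+|s_i|. By averaging, some end of a_i and some end of a_{i+1} have product at least μ+dist(0,[s_i,s_{i+1}]).

The case of a chain consisting of two points is immediate. Otherwise all links have weight at least 7/2.

If s_i ≥ 0, then every end of a_i has product at least μ+s_i−2 with η. This follows by downward induction. One passes across a_i, then across the next link, and then to η. All three products are at least μ+s_i, and hyperbolicity is used twice. The symmetric statement holds when s_i ≤ 0.

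This settles the lemma unless some link has s_i ≤ 0 ≤ s_{i+1}. In that case we obtain three consecutive products, bounded below by μ+|s_i|−2, μ and μ+s_{i+1}−2. One of the outer two is at least μ−1. Combine that one with the middle one first, and then with the other. ∎

**Lemma 7.2.** *For points of X, the d′-Gromov product satisfies*

(x|z)′_m ≤ max{7/2, (x|z)_m+3}. (8)

*Moreover, suppose d(x,z)+d(y,t) is within 2 of the largest of the three pairing sums of x,y,z,t. Then*

d′(x,y)+d′(z,t) ≤ d′(x,z)+d′(y,t)+14. (9)

*Proof.* Take a reduced chain from x to z, and use (7) with e = m. If μ > 7/2, then D(m,a_i) = w(m,a_i) ≥ μ+|s_i|. So Lemma 7.1 gives μ ≤ (x|z)_m+3. This proves (8).

For (9), solve the equations

r_x+r_z = d(x,z)+1, r_y+r_t = d(y,t)+1, r_x+r_y = d(x,y), r_x+r_t = d(x,t).

The hypothesis gives r_z+r_t ≥ d(z,t) and r_z+r_y ≥ d(z,y). If all four radii are nonnegative, let m lie in all four balls. Otherwise let m be one of x,y,z,t whose radius is negative. In both cases (x|z)_m and (y|t)_m are at most 1/2. By (8), the corresponding d′-products are at most 7/2. The triangle inequality through m gives (9). ∎

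**Lemma 7.3.** *Let a chain of weight S join points x,z. Let v ∈ V and μ = (d′(v,x)+d′(v,z)−S)/2.*

(a) *If μ > 7, then ∠_v(x,z) ≤ 1.*

(b) *If S < d′(x,z)+1 and the chain avoids v, then ∠_v(x,z) ≤ Θ.*

*Proof.* Assume the chain is reduced. Suppose a subchain satisfies d′(v,a_i) ≥ μ′+|s_i−s| for some s and some μ′ > 7. For every m ∈ v we then have

D(m,a_i) ≥ D(v,a_i) ≥ d′(v,a_i).

By Lemma 7.1, any ends ξ,η of its first and last terms satisfy (ξ|η)_m > 4. If ∠_v(ξ,η) > 1, choose m ∈ v with coordinate between theirs. Then (1) and (2) give (ξ|η)_m ≤ 3, a contradiction. So ∠_v(ξ,η) ≤ 1. Together with (7), this proves (a).

In (b) we have μ > −1/2, and we may assume μ ≤ 7. The terms with s_i < μ−7 form the left tail, and those with s_i > 7−μ form the right tail. The preceding paragraph applies to each nonempty tail.

Let b₀ be the last term of the left tail, or x if that tail is empty. Define b_{j+1} similarly on the right. The terms b₁,…,b_j between them are lines with positions in (−15/2,15/2), so j ≤ 3.

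Put δ_i = min{D(v,b_i),1} for 1 ≤ i ≤ j, and δ₀ = δ_{j+1} = 0. Let λ_i be the length of the part of the link (b_i,b_{i+1}) with positions in [−15/2,15/2]. By (7), the omitted length on the left is at most D(v,b₀), and that on the right is at most D(v,b_{j+1}). So (P2) gives

∠_v(b_i,b_{i+1}) ≤ λ_i − δ_i − δ_{i+1} + 2.

The right side is at least 1, so this also holds when (P2) does not apply. By Lemma 4.1, |I_v(b_i)| ≤ q+2δ_i for 1 ≤ i ≤ j. Adding these bounds, and 1 for each tail,

∠_v(x,z) ≤ 2 + 15 + 2(j+1) + jq ≤ 3q+25. ∎

### Lifting quadrilaterals

Consider points x₀,…,x₄ with x₄ ∈ Nx₀. Declare each of the four sides (x_i,x_{i+1}) either *rigid* or *flexible*. A flexible side carries a chain of weight less than d̄(x̄_i,x̄_{i+1})+ε, where 0 < ε ≤ 1.

A *bend* at a line v on such a chain applies an element of ⟨ρ_v⟩ to everything after v. It preserves weights and images modulo N, and it moves each rigid side by an element of N.

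Call a pair of points *tame* if its angle at every v ∈ V is at most Λ/2+q+9.

**Lemma 7.4.** *Finitely many bends achieve x₄ = x₀ in each of the following cases.*

(a) *At most two sides are rigid, and all their angles are at most Θ+11.*

(b) *Only (x₀,x₁) is rigid, and it is tame. In addition, either the second and fourth sides are trivial chains, or (x̄₁|x̄₂)_{v̄} + (x̄₃|x̄₀)_{v̄} > 16 for all v ∈ V.*

*Proof.* Suppose ∠_v(x₀,x₄) > Λ/2+3 and some flexible side has angle greater than Θ at v. By Lemma 7.3(b), its chain contains v. By (5), a bend there lowers d(x₀,x₄) by more than 2. After finitely many bends, no such v remains.

Suppose that still x₄ ≠ x₀. At the lines supplied by Lemma 5.1, all flexible sides now have angle at most Θ.

In case (a), the total angle is at most 4Θ+22 = 12q+122. By (4) and q > 12, this is less than Λ−3q−32, a contradiction.

In case (b), at each line the second or the fourth side has angle at most 1, by Lemma 7.3(a). The total angle is then at most

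Λ/2+q+9+2Θ+1 = Λ/2+7q+60 < Λ−q−6.

So Lemma 5.1 must supply two lines v,w. By (P3), every point x has c_v(x) ∈ I_v(w)⁺ or c_w(x) ∈ I_w(v)⁺. Hence at one of these lines, two of the points x₀,x₁,x₃ have angle at most q+6. At that line the total angle is at most

max{q+6+3Θ, (Λ/2+q+9)+(q+6)+Θ} = Λ/2+5q+40.

By (4), this is less than Λ−3q−32, again a contradiction. ∎

Let Y = (X/N,d̄). Given four points of Y, lift the quadrilateral x̄,z̄,ȳ,t̄ using (a), with all sides flexible. By hyperbolicity of X, one of the two sums of opposite sides is within 2 of the largest pairing sum. Apply (9) and let ε → 0. This shows that Y satisfies the four-point inequality with additive constant 14.

Let X̄ be H(Y) with its metric divided by 7. Then X̄ satisfies (S1), and the map X → X̄ is equivariant and (1/7)-Lipschitz. Until the last step we use the unscaled metric d̄.

Call v̄ a *gate* for (x̄,ȳ) if every chain between lifts of x̄ and ȳ of weight less than d̄(x̄,ȳ)+1 contains a lift of v̄. A gate is *between* x̄ and ȳ, meaning that the triangle inequality through it is an equality. If v̄ is a gate and ā is between x̄ and ȳ, then considering chains through ā gives

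d̄(v̄,ā) = |d̄(x̄,v̄) − d̄(x̄,ā)|. (10)

Lemma 7.4(b) with two trivial sides, together with Lemma 7.3(b), gives:

If (x,y) is tame, then d̄(x̄,ȳ) = d′(x,y), and ∠_v(x,y) > Θ implies that v̄ is a gate for (x̄,ȳ). (11)

## 8. The new lines

Let ḡ ∈ Ḡ be an element that is not small. By (S3), each of its lifts translates a line, and that line is not in V. Choose a lift g whose translation length ‖g‖ is within 1/2 of the infimum over all lifts. Let M be its line, and let τ be the stable translation length of g for d′.

**Lemma 8.1.** *Every pair of points of M is tame. For p ∈ M and j ≥ 0,*

jτ ≤ d′(p,g^jp) = d̄(p̄,ḡ^jp̄) ≤ jτ+7. (12)

*Moreover, τ/7 ≥ 2/21.*

*Proof.* Let v ∈ V, let x ∈ M and y ∈ [x,gx], and suppose α = ∠_v(x,y) > 1. For a suitable r = ρ_v^{±1}, (1) and (2) give

‖rg‖ ≤ d(x,ry)+d(y,gx) ≤ ‖g‖+|α−Λ|−α+4.

By the choice of g, α ≤ Λ/2+9/4.

Now suppose some pair of points of M has angle greater than Λ/2+9/2 at v. Lemma 4.2 and (1) give two points of M with angle Λ/2+5/2 at distance at most Λ/2+21/2. So ‖g‖ < Λ/2+21/2. Lemma 4.1 then gives

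diam c_v(M) ≤ ‖g‖+7ℓ_v+10 < Λ/2+q+9.

This proves tameness.

The sequence d′(p,g^jp) is subadditive. By (8), subtracting 7 makes it superadditive. With (11), this gives (12).

Finally, take a reduced chain of weight S between points x,z ∈ M. It contains j ≤ S/7 lines. Apply (P2) at M to its links. Apply Lemma 4.1 to its lines, with Q ≤ ℓ_M+48. Summing as in Lemma 7.3(b),

d(x,z) = ∠_M(x,z) ≤ S+2(j+1)+j(ℓ_M+48) ≤ S(ℓ_M+57)/7+2.

Since ‖g‖ ≥ ℓ_M > 6, we get τ/7 ≥ ℓ_M/(ℓ_M+57) ≥ 6/63 = 2/21. ∎

Put

E = E(ḡ) = {u ∈ Ḡ : uḡ^ju⁻¹ = ḡ^{±j} for some j ≥ 1}.

For p ∈ M, u ∈ Ḡ and e = ±1, write x_j = ḡ^jp̄ and y_j = ux_{ej}. For k,k′ ≥ 1 put

Ω(k,k′) = (k+k′)τ − ½( d̄(x_k,y_{k′}) + d̄(x_{−k},y_{−k′}) ).

If u ∈ E and e is the appropriate sign, then d̄(x_j,y_j) is bounded. So by (12), Ω(k,k′) ≥ 2kτ−O(1) for k′ ≥ k. The next proposition gives a converse.

**Proposition 8.2.** *One can choose p ∈ M so that the following hold.*

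(a) *If for some k we have Ω(k,k′) > 7τ+21 for all large k′, then u ∈ E.*

(b) *E acts on ℝ as a discrete infinite cyclic or infinite dihedral group, with small kernel, and ḡ translates by τ.*

(c) *If ḡ is a least translation for this action, there is an E-equivariant 1-Lipschitz map ℝ → Δ(Y), s ↦ f_s, with f_{jτ}(x_j) ≤ 7/2 for all j.*

*Proof.* **Case A: all angles at lines of V between points of M are at most Θ+11.**

Choose p fixed by a reflection of E_M, if there is one. Use Lemma 7.4(a) to lift the quadrilateral x_{−k}, x_k, y_{k′}, y_{−k′}, with its first and third sides rigid. We obtain x^± ∈ M and y^± ∈ ũM, where ũ is a lift of u. Suppose ũ ∉ E_M. We show that Ω(k,k′) ≤ 7τ+20+ε.

If d(x⁻,y⁻)+d(x⁺,y⁺) is within 2 of the largest pairing sum, then (9) gives Ω(k,k′) ≤ 7+ε.

Otherwise this sum is the smallest of the three, and the other two differ by at most 2. Let m^± ∈ [x⁻,x⁺] be at distance (y^±|x^∓)_{x^±} from x^±. Hyperbolicity for m^±, y^±, x⁻, x⁺ gives (x^±|y^±)_{m^±} ≤ 1. By (8), the corresponding d′-products are at most 4.

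The signed distance from m⁻ to m⁺ along M is

½( d(x⁻,y⁺)+d(x⁺,y⁻)−d(x⁻,y⁻)−d(x⁺,y⁺) ).

By (S4), it lies in [0, 7‖g‖+5]. So either m⁺ ∈ [m⁻,g⁷m⁻], or m⁺ is within 5 of g⁷m⁻. In both cases, (8) and (12) give d′(m⁻,m⁺) ≤ 7τ+12.

Bound d′(x⁻,x⁺) ≥ 2kτ and d′(y⁻,y⁺) ≥ 2k′τ from above by passing through m⁻ and m⁺. This yields

Ω(k,k′) ≤ 4+4+d′(m⁻,m⁺)+ε ≤ 7τ+20+ε.

Thus the hypothesis of (a) forces u into the image of E_M, which lies in E. Every element of E satisfies that hypothesis for a suitable sign, so E is the image of E_M. Also N∩E_M = 1, by (12) and the freeness of N on X. Rescaling the action of E_M on M gives (b).

In (c), the choice of p makes the set {x_j} invariant under E. Put

f_s(y) = 7/2 + inf_j ( d̄(y,x_j)+|s−jτ| ).

This function lies in Δ(Y) by (12), and it has the required properties.

**Case B: some v ∈ V has angle greater than Θ+11 between two points of M.**

By Lemma 4.2, M contains a segment J whose endpoints have angle Θ+9 at v, and on which h_v ≤ 3. Let p be its first endpoint in the direction of g. Put v_i = gⁱv.

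Every point of gⁱJ has d′-distance 7/2 from v_i. By Lemma 4.2, the endpoints of any segment of M containing gⁱJ have angle at least Θ+3 at v_i.

By (11), any finite set of the v̄_i consists of gates for (x_{−j},x_j) when j is large. By (10), the v̄_i therefore embed isometrically in ℝ. They form an unbounded orbit of ḡ, so

d̄(v̄_i,v̄_j) = |i−j|τ.

Put ψ_±(ā) = (x_{±k}|y_{±k′})_ā. These functions are 1-Lipschitz. By the triangle inequality, ψ₊+ψ₋ ≥ Ω(k,k′) everywhere. We use the following criterion.

(†) *Suppose Ω(k,k′) > 16, both ψ_±(v̄_i) exceed 8, and gⁱJ ⊂ [g^{−k}p,g^kp]. Then v̄_i is a gate for (y_{−k′},y_{k′}).*

To prove it, take any chain for that pair whose weight is less than the distance plus 1. Use it as the third side in Lemma 7.4(b), with first side (g^{−k}p,g^kp). After bending, the second and fourth sides have angle at most 1 at v_i, by Lemma 7.3(a). So the third side has angle greater than Θ there, and its chain contains v_i.

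*Proof of (a).* We have ψ₊(v̄_k) ≤ 7/2 and ψ₋(v̄_{−k}) ≤ 7/2. Let i₀ ≤ k be the first index at least −k with ψ₊(v̄_{i₀}) ≤ 8.

For i₀−7 ≤ i ≤ i₀ we have ψ₊(v̄_i) ≤ 8+7τ, so ψ₋(v̄_i) > 8. In particular, i₀−7 > −k. For the seven indices i₀−7 ≤ i < i₀ we therefore also have ψ₊(v̄_i) > 8. This prevents g^kp from lying in gⁱJ. So (†) applies to all seven indices.

Pass to an unbounded set of k′ on which i₀ is constant, and call the seven gates a₀,…,a₆. Thus ḡa_i = a_{i+1}.

Put g′ = uḡu⁻¹. It shifts the sequence uv̄_j. For large k′, all members of this sequence within any fixed distance of a₀ are gates for (y_{−k′},y_{k′}). Measure positions by the distance from y_{−k′}. By (10), the positions of both sequences are arithmetic progressions with difference ±τ.

Each a_i lies between two consecutive members of the sequence uv̄_j. Hence g′a_i and g′⁻¹a_i also lie between consecutive members, and so between y_{−k′} and y_{k′}. After possibly replacing g′ by its inverse, g′a_i has the same position as a_{i+1} for 0 ≤ i ≤ 5. By (10), g′a_i = a_{i+1}.

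So c = ḡ⁻¹g′ fixes a₀,…,a₅. The six elements ḡⁱcḡ⁻ⁱ, 0 ≤ i ≤ 5, all fix a₅, so they generate a small subgroup K. By Propositions 6.3 and 2.4, ḡ normalizes K. Since K is finite and g′ ∈ ḡK, we have g′^j = ḡ^j for some j ≥ 1. Hence u ∈ E.

*Proof of (b) and (c).* Let u ∈ E, with the appropriate sign e. For k′ ≥ k we have ψ_±(v̄) ≥ kτ−O(1). Taking k large, (†) shows that u⁻¹v̄ is a gate for (x_{−k′},x_{k′}) for all large k′.

By (10), every finite subset of the orbit O = Ev̄ embeds isometrically in ℝ, and hence so does O. Choose the embedding ι with ι(v̄_j) = jτ. The action of E on O extends to ℝ. It is discrete, because distinct points of O are at least 7 apart. Its kernel fixes v̄, so it is small. This proves (b). For (c), take

f_s(y) = inf_{a∈O} ( d̄(y,a)+|s−ι(a)| ). ∎

### Completion of the proof of Proposition 3.1

By Proposition 8.2(b), every element f of infinite order in E(ḡ) satisfies E(f) = E(ḡ). It follows that each of these groups is its own normalizer.

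Choose one group E from each conjugacy class of such groups, and take ḡ to be a least translation in it. Apply Proposition 8.2 to this ḡ, and put

L(s) = P(f_s) ∈ H(Y).

The map L is E-equivariant and 1-Lipschitz. It is a geodesic, because ḡ shifts its parameter by τ, which is the stable translation length of ḡ by (12). Also d̄(L(jτ),x_j) ≤ 7/2. The lines of the new stage are all Ḡ-translates of these geodesics.

Let u ∉ E, x,y ∈ L and x′,y′ ∈ uL. Suppose

d̄(x,y)+d̄(x′,y′)−d̄(x,x′)−d̄(y,y′) > 2(7τ+28).

Extending either segment along its line does not decrease the left side. So we may take the four points to be L(±kτ) and uL(±ek′τ), for a suitable sign e and any sufficiently large k,k′. Replacing these points by x_{±k} and y_{±k′} moves each by at most 7/2. This gives Ω(k,k′) > 7τ+21, contrary to Proposition 8.2(a).

After dividing the metric by 7, we have ℓ_L = τ/7, and the resulting inequality is exactly (S4). It also shows that E is the full stabilizer of L. An element translating L determines E, so it stabilizes no other line. Together with Lemma 8.1 and Proposition 8.2(b), this proves (S2).

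An element that is not small has infinite order by (12). It therefore translates the line of its own group E, which proves (S3). Condition (S1) was proved in Section 7. The block system and (S5) were obtained in Section 6.

This proves Proposition 3.1, and with it the Theorem. ∎
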